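\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,longtable}
\newcommand{\bP}{\mathbb P}\newcommand{\bZ}{\mathbb Z}\newcommand{\bC}{\mathbb C}\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}
\newcommand{\tS}{\widetilde S}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tor}{Tor}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Connectedness of the moduli of canonical Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

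\begin{abstract}
We study how the deformation families of smooth Fano threefolds are joined in the moduli stack of Gorenstein canonical Fano threefolds. We prove that two smooth Fano threefolds which are neither toric nor products lie in the same connected component if and only if they have the same degree and index. These $82$ families therefore lie in exactly $29$ components. The statement fails for products: the family of $\bP^1$ times a del Pezzo surface of degree one is connected to no other family.

The proof moves two threefolds until they contain the same anticanonical K3 surface, and then joins them while keeping this surface fixed. This reduces connectedness to a condition on Picard lattices.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Iskovskikh, Mori and Mukai, smooth Fano threefolds form $105$ deformation families; see \cite{MM81,IP99}. The families stay apart if Gorenstein terminal singularities are allowed, because such threefolds have unobstructed deformations \cite{Nam97}. With canonical singularities they begin to meet. For instance, the cone over the sextic del Pezzo surface can be smoothed both to $(\bP^1)^3$ and to the flag threefold \cite[\S2]{JR11}.

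This raises an analogue of Hartshorne's connectedness problem: which families can be joined by a chain of deformations through Gorenstein canonical Fano threefolds? We answer this question for all families that are neither toric nor products.

\subsection{Connected components of the moduli stack}

Let $\cM$ be the moduli stack of Gorenstein canonical Fano threefolds. We write $X\sim X'$ if $X$ and $X'$ lie in the same connected component of $\cM$.

\begin{thm}\label{thm:main}
Let $X$ and $X'$ be smooth Fano threefolds, neither of which is toric or a product. Then $X\sim X'$ if and only if $X$ and $X'$ have the same anticanonical degree and the same Fano index.

In particular, these $82$ families lie in exactly $29$ connected components of $\cM$, of the following degrees:
\[
\begin{array}{ll}
\text{index }1: & 2,4,6,\dots,42\text{ and }46;\\
\text{index }2: & 8,16,24,32,40,48;\\
\text{index }3: & 54.
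\end{array}
\]
\end{thm}

Some restriction on the families is necessary.

\begin{thm}\label{thm:product}
The threefolds $\bP^1\times V$, where $V$ is a Du Val del Pezzo surface of degree one, form a connected component of $\cM$.
\end{thm}

Thus family 10.1 is not connected to families 1.3 and 2.2, although all three have degree $6$ and index $1$. We do not treat the $18$ toric families or the products 6.1, 7.1, 8.1 and 9.1. We also make no claim about components of $\cM$ with no smooth member.

\subsection{A criterion in terms of K3 surfaces}

For a smooth Fano threefold $X$, let $\Lambda_X$ be $\Pic(X)$ with the form $(A,B)\mapsto A\cdot B\cdot(-K_X)$. Let $(S,h)$ be a polarized K3 surface with Du Val singularities and minimal resolution $\tS$. We say that $(S,h)$ \emph{carries} $X$ if there is a primitive isometric embedding $\Lambda_X\hookrightarrow\Pic(\tS)$ sending $-K_X$ to $h$. Let $r(S)$ be the least $h$-degree of an elliptic pencil on $\tS$, with $r(S)=\infty$ if there is none.

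\begin{thm}\label{thm:criterion}
Let $X_1,X_2$ be smooth Fano threefolds of index one and degree $D$, neither a product. Suppose that $(S,h)$ carries both, and that one of the following holds:
\begin{equation}\label{eq:range}
D\ge24;\qquad D\ge10\text{ and }r(S)\le3;\qquad D\in\{6,8\}\text{ and }r(S)=2.
\end{equation}
Then $X_1\sim X_2$.
\end{thm}

\subsection{Outline of the proof}

By a properness theorem of Kaloghiros, Liu, Petracci and Zhao \cite{KLPZ26}, the families of $X_1$ and $X_2$ have canonical degenerations $X_1'$ and $X_2'$ that contain $S$. The problem is to connect these two.

If $r(S)\ge5$, both are pulled back from the universal extension of a canonical curve, and we interpolate linearly. This fails if $r(S)\le4$. In that case we extend the elliptic pencil to $X_i'$ and write the equations of $X_i'$ on an extension of vector bundles over $\bP^1$. We then let the extension split, while perturbing one equation so that the limit is rational. Rationality forces the limit to have canonical singularities. The two limits lie in one linear family, which proves Theorem \ref{thm:criterion}.

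For Theorem \ref{thm:main}, we construct enough K3 surfaces carrying two families. Each comes from one or two explicit vectors in $\Lambda_X^\vee$.

\subsection{History and prior work}

Christophersen and Ilten \cite{CI14,CI16} studied Hilbert schemes of anticanonically embedded Fano threefolds. They classified the Gorenstein toric degenerations in degree at most $12$, some of which are shared by several families. Kaloghiros and Petracci \cite{KP21} showed that different families also meet in the K-moduli stack. Corti, Hacking and Petracci \cite{CHP24} gave a general construction of smoothings of Gorenstein toric Fano threefolds, which yields common degenerations one polytope at a time. We know of no earlier general connectedness theorem.

The study of Fano threefolds through their K3 sections goes back to Iskovskikh and Mukai. The underlying deformation theorem is due to Beauville \cite{Bea04}, and we use its global form from \cite{KLPZ26}. Universal extensions come from \cite{Wah97,ABS17,CDS20}. The scroll and syzygy methods of Section \ref{sec:fixed} build on \cite{SD74,Sch86,JK04,CPS05,JR06}. Our split limits resemble the threefolds constructed in genus $12$ in \cite[\S5]{KLPZ26}.

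\subsection{Conventions and notations}

We work over $\bC$. A \emph{Fano threefold} is Gorenstein canonical, and a \emph{K3 surface} may have Du Val singularities. The degree is $D=(-K_X)^3=h^2=2g-2$. Families are numbered as in \cite{MM81,IP99}, with 4.13 the family added in the erratum to \cite{MM81}. A \emph{degeneration} of a smooth Fano threefold is a point of $\cM$ in the closure of its family.

\section{Preliminaries}

\subsection{Fano threefolds and their K3 sections}

A general member $S\in|-K_X|$ of a Fano threefold is a K3 surface \cite{Rei83}. We say that $X$ \emph{contains} $(S,h)$ if $S\in|-K_X|$ and $h=-K_X|_S$. Being a Fano threefold is an open condition in flat projective families, by \cite{Elk78}.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $X$ contains $(S,h)$, the divisibility of $h$ in $\Pic(\tS)$ depends only on the connected component of $X$ in $\cM$. For smooth $X$ it is the Fano index.
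\item Any contraction $X\to Z$ of a Fano threefold extends to its small deformations.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The K3 members of $|-K_X|$ form an irreducible family, and they extend to deformations of $X$ because $H^1(-K_X)=0$. By simultaneous resolution, the divisibility is locally constant. For smooth $X$ and $S$, the lattice $\Pic(X)$ is primitive in $H^2(S,\bZ)$ by the Lefschetz theorem.

(2) The pullback of a very ample line bundle on $Z$ extends because $H^2(\cO_X)=0$. Its powers have no higher cohomology by Kawamata--Viehweg vanishing, so their sections extend too.
\end{proof}

Put $R(S)=\bigoplus_{m\ge0}H^0(S,mh)$. An \emph{extension} of $R(S)$ is a graded algebra $A$ with a nonzerodivisor $z\in A_1$ and an isomorphism $A/zA\simeq R(S)$. The anticanonical ring of a Fano threefold containing $(S,h)$ is an extension.

\begin{lem}\label{lem:rational}
If $A$ is an extension of $R(S)$ and $X=\Proj A$ is a rational variety, then $X$ is a Fano threefold containing $(S,h)$.
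\end{lem}

\begin{proof}
The ring $R(S)$ is a normal Gorenstein domain with $a$-invariant $0$, so $A$ is one with $a$-invariant $-1$. The sheaf $\cO_X(1)$ is invertible along $S$ because $h$ is Cartier, and elsewhere it is generated by $z$. Hence $X$ is normal and Gorenstein, and $S$ is an ample anticanonical divisor.

By \cite{Elk78}, $X$ has rational singularities near $S$, hence outside a finite set. By Ishii's theorem \cite{Ish91}, such a threefold either has rational singularities or is a cone over a K3 or abelian surface. These cones are not rational varieties.
\end{proof}

The condition $r(S)=1$ means that $|h|$, and hence $|-K_X|$, has base points \cite{SD74}.

\begin{thm}[{\cite[Theorem 1.1]{JR06}}]\label{thm:JR}
Let $X$ be a Fano threefold of degree $D\ge4$ such that $|-K_X|$ has base points. Then one of the following holds.
\begin{enumerate}
\item[(a)] $D=4$, $X$ has a fibration over $\bP^1$, and its anticanonical image is $\mathbb F_1$.
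\item[(b)] $D=6$ and $X=\bP^1\times V$, with $V$ a Du Val del Pezzo surface of degree one.
\item[(c)] The anticanonical image of $X$ is a cone over a rational normal curve.
\end{enumerate}
In each degree, the threefolds of type \textup{(c)} form an irreducible family.
\end{thm}

The last assertion follows from the explicit description in \cite{JR06}. A threefold of type (c) is the anticanonical model of the blowup of a double cover of $\bP(\cO(g)\oplus\cO(g-4)\oplus\cO)$ along a smooth curve in its smooth locus. The cover and the curve are determined by members of open subsets of two fixed linear systems.

\subsection{Moduli of pairs and lattices}

\begin{thm}[{\cite[\S3.4]{KLPZ26}}]\label{thm:proper}
Let $X$ be a smooth Fano threefold of index one. The stack of pairs $(X',S)$, with $X'$ a degeneration of $X$ and $S\in|-K_{X'}|$ a K3 surface, is proper and surjective over the Noether--Lefschetz locus of $\Lambda_X$ in the moduli stack of polarized K3 surfaces. In particular:
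\begin{enumerate}
\item if $(S,h)$ carries $X$, then some degeneration of $X$ contains $(S,h)$;
\item a family of such pairs over a punctured curve has at most one limit.
\end{enumerate}
\end{thm}

We give the dual lattice $\Lambda_X^\vee$ the inverse form.

\begin{lem}\label{lem:glue}
Let $X$ be smooth of index one, and put $h=-K_X$. Let $p_1,\dots,p_k\in\Lambda_X^\vee$, where $\rho(X)+k\le10$. Let $G$ be an even symmetric integer matrix such that $(p_i\cdot p_j)-G$ is positive definite. Define $M=\Lambda_X\oplus\bZ\xi_1\oplus\dots\oplus\bZ\xi_k$ by
\[
\xi_i\cdot A=p_i(A)\quad(A\in\Lambda_X),\qquad \xi_i\cdot\xi_j=G_{ij}.
\]
Then there is a polarized K3 surface $(S,h)$ with $\Pic(\tS)=M$. It carries $X$, and $\langle h,\xi_1,\dots,\xi_k\rangle$ is primitive in $M$. If $G_{11}=0$ and $p_1(h)>0$, then $r(S)\le p_1(h)$.
\end{lem}

\begin{proof}
The vectors $\xi_i-p_i$ are orthogonal to $\Lambda_X$ and have negative definite Gram matrix. So $M$ is even and hyperbolic of rank at most $10$, and it is the Picard lattice of a smooth K3 surface \cite[Corollary 2.9]{Mor84}. After a sign change and reflections, $h$ is nef, and we let $S$ be its ample model. Primitivity is clear, since $h$ is primitive in $\Lambda_X$.

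An isotropic class of positive degree is effective. Reflecting it in $(-2)$-curves until it is nef does not raise its degree, and gives a multiple of an elliptic pencil.
\end{proof}

\section{Fano threefolds containing a fixed K3 surface}\label{sec:fixed}

In this section we prove Theorem \ref{thm:criterion}. Throughout, $h$ is primitive.

\subsection{Surfaces without pencils of low degree}

\begin{prop}\label{prop:linear}
If $D\ge24$ and $r(S)\ge5$, then any two Fano threefolds containing $(S,h)$ lie in the same connected component of $\cM$.
\end{prop}

\begin{proof}
Let $C\in|h|$ be smooth, and suppose that its Clifford index $c$ is at most $2$. By \cite{GL87} and \cite[Lemma 8.3]{Knu01}, there is a smooth curve $E\subset\tS$ with $0\le E^2\le c+2$ and $h\cdot E=E^2+c+2$. If $E^2>0$, the Hodge index theorem gives $D\le18$. If $E^2=0$, then $r(S)\le4$. Both are excluded, so $c\ge3$.

We use the following facts about canonical curves with $g\ge11$ and $c\ge3$; see \cite{Wah97,ABS17} and \cite[\S\S3--5]{CDS20}. The ideal of $C$ is generated by a row $f$ of linearly independent quadrics, whose syzygies are generated by a matrix $\sigma$ of linear forms. One has $H^0(N_C(-2))=0$. Finally, let $T$ be the space of first-order deformations of weight $-1$ of the cone over $C$. There is a flat graded deformation of this cone over the affine space $T$, with equations
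\[
f+f_1(\tau)+f_2(\tau)=0.
\]
Here $f_i$ is homogeneous of degree $i$ in $\tau\in T$, and $f_1(\tau)$ represents $\tau$.

Let $A$ be an extension of $R(S)$, and choose $u\in A_1$ so that $C=\{u=z=0\}$. Write the equations of $A$ as $f+f_1'+f_2'$ and their syzygies as $\sigma+\sigma_1$, where subscripts denote degrees in $(u,z)$. After translating the other variables by linear forms in $u,z$, we have $f_1'=f_1(u\tau_1+z\tau_2)$ for some $\tau_1,\tau_2\in T$. The relations
\[
f\sigma_1=-f_1'\sigma,\qquad f_2'\sigma=-f_1'\sigma_1
\]
determine first $\sigma_1$ and then $f_2'$, because $H^0(N_C(-2))=0$. Thus $A$ is the pullback of the above deformation along $(u,z)\mapsto u\tau_1+z\tau_2$.

These pullbacks give a flat family of projective schemes over $T\times T$. Its Fano locus is open, hence irreducible, and contains both threefolds.
\end{proof}

\subsection{Models over the projective line}

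Let $\cV=\bigoplus\cO(e_i)$ be a nef vector bundle of degree $d\ge3$ on $\bP^1$, with $e_1\ge e_2\ge\cdots$. Let $x_i$ be the fibre coordinate of the $i$-th summand. A \emph{form of type} $(\delta,b)$ is a section of $\Sym^\delta\cV\otimes\cO(-b)$. In such a form, the coefficient of $x_{i_1}\cdots x_{i_\delta}$ has degree $e_{i_1}+\dots+e_{i_\delta}-b$ on $\bP^1$.

\begin{defn}
For $1\le r\le4$, an \emph{$r$-model} on $\cV$ is a sheaf of graded algebras on $\bP^1$ with generators $\cV$ in degree one, and with the following further generators and relations.
\[
\begin{array}{c|l|l|l}
r&\text{further generators}&\text{relations}&\text{type }(\delta,b)\text{ of }\Phi\\\hline
1&y,w\text{ of degrees }2,3&w^2=y^3+\Psi y+\Phi&(6,6d-12)\\
2&w\text{ of degree }2&w^2=\Phi&(4,2d-4)\\
3&\text{none}&\Phi=0&(3,d-2)\\
4&\text{none}&\Psi=\Phi=0&(2,b)
\end{array}
\]
For $r=1$, the generators $y,w$ span $\cO(2d-4),\cO(3d-6)$, and $\Psi$ has type $(4,4d-8)$. For $r=2$, the generator $w$ spans $\cO(d-2)$. For $r=4$, the form $\Psi$ has type $(2,b')$, where $b'\ge b$ and $b+b'=d-2$.

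A \emph{model of $S$} is an $r$-model $\cR$ on a nef bundle $\cE$ of rank $r$ such that $H^0(\cR)=R(S)$ and all fibres of $\cR$ have Krull dimension two. A \emph{lifting} of $\cR$ consists of an exact sequence
\begin{equation}\label{eq:ext}
0\longrightarrow\cO\stackrel{z}{\longrightarrow}\cV\longrightarrow\cE\longrightarrow0
\end{equation}
and an $r$-model $\cA$ on $\cV$ whose forms reduce modulo $z$ to those of $\cR$. The lifting is \emph{split} if \eqref{eq:ext} splits. We put $X_\cA=\Proj H^0(\cA)$.
\end{defn}

\begin{lem}\label{lem:flat}
For any lifting, $H^0(\cA)$ is an extension of $R(S)$. A family of liftings gives a flat projective family of threefolds $X_\cA$.
\end{lem}

\begin{proof}
In each fibre, $z$ and the relations form a homogeneous regular sequence. So the graded pieces $\cA_m$ are locally free, also in families, and the sequences $0\to\cA_{m-1}\to\cA_m\to\cR_m\to0$ are exact. Each $\cA_m$ is a quotient of a nef bundle, so $H^1(\cA_m)=0$. Both claims follow by taking sections and applying base change.
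\end{proof}

For the rest of this subsection, assume \eqref{eq:range} and $r=r(S)\in\{2,3,4\}$.

\begin{lem}\label{lem:model}
The surface $S$ has an $r$-model with $d=g+1-r$. If $r=4$, then $2\le b\le b'\le d-4$.
\end{lem}

\begin{proof}
By \cite{SD74}, $|h|$ is base point free. It embeds $S$ if $r\ge3$, and $S$ is cut out by quadrics if $r=4$. Let $\pi\colon\tS\to\bP^1$ be an elliptic pencil of degree $r$, and put $\cR=\bigoplus\pi_*\cO(mh)$ and $\cE=\cR_1$. The image of a general fibre spans a $\bP^{r-1}$; for $r=4$, note that $S$ contains no plane quartic. Hence $\cE$ is generically globally generated, so it is nef, of degree $g+1-r$.

Since $R^1\pi_*\cO(mh)=0$ for $m>0$, the fibres of $\cR$ are the section rings of the fibres of $\pi$. They are Gorenstein of dimension two, with $a$-invariant zero. Modulo two general linear forms, they have Hilbert function $(1,r-2,1)$ and socle in degree two. For $r=2,3,4$ respectively, they therefore define a quartic in $\bP(1,1,2)$, a plane cubic, and an intersection of two quadrics. The types of the relations follow from adjunction.

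Let $r=4$, so that $d\ge10$, and write $\cE=\bigoplus\cO(a_i)$ with $a_1\ge\dots\ge a_4$. On a general fibre, the quadric $\Psi$ has rank at least three. Thus $2a_2\ge b'$ and $a_1+a_3\ge b'$. It follows that $b'\le2d/3<d-3$.
\end{proof}

Let $Y\subset\bP^g$ be the image of $\bP(\cE)$. It is a rational normal scroll of dimension $r$ and degree $d\ge3$, so its ruling is unique.

\begin{prop}\label{prop:lift}
Every Fano threefold $X$ containing $(S,h)$ is of the form $X_\cA$ for a lifting $\cA$ of the model in Lemma \ref{lem:model}.
\end{prop}

\begin{proof}
\textbf{Case 1: $r=2$.} The threefold $X$ is hyperelliptic, $D\ge6$, and $h$ is primitive. By \cite[Theorem 1.5]{CPS05}, $X$ is the anticanonical model of a double cover of some $\bP(\cV)$, branched along a form of type $(4,2d-4)$. The hyperplane $z=0$ cuts the corresponding scroll in the irreducible surface $Y$. So $z$ vanishes nowhere on $\bP^1$, and $\cV/z=\cE$.

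The restricted branch divisor and the branch divisor of $\cR$ are linearly equivalent, and they agree over the smooth locus of $Y$. Hence they are equal.

\smallskip
\textbf{Case 2: $r=3$ or $4$.} We first extend $Y$ to a scroll containing $X$. Let $P$ be the coordinate ring of $\bP^g$. Put
\[
L_i=\Tor_i^P(I_S,\bC)_{i+2},\qquad L_i'=\Tor_i^P(I_Y,\bC)_{i+2}.
\]
The $L_i'$, for $0\le i\le d-2$, are the terms of the Eagon--Northcott resolution of $I_Y$. They form a subcomplex of the linear strand $(L,\partial)$ of $I_S$.

If $r=3$, then $L'=L$, because $I_S/I_Y$ starts in degree three. If $r=4$, then in degrees $m\le3$ the module $I_S/I_Y$ is
\[
H^0(\Sym^{m-2}\cE\otimes\cO(b))\oplus H^0(\Sym^{m-2}\cE\otimes\cO(b')).
\]
By Green's vanishing theorem \cite[(3.a.1)]{Gre84}, its linear strand vanishes in positions $i>b'$. So in both cases $L_{d-3}'=L_{d-3}$.

The minimal resolution of $I_X$ over $P[z]$ reduces modulo $z$ to that of $I_S$. Its linear strand is therefore $(L,\partial+zc)$, where the maps $c_i\colon L_i\to L_{i-1}$ are constant and $\partial c+c\partial=0$. Let $\bar c_i\colon L_i'\to L_{i-1}/L_{i-1}'$ be the induced maps. We have seen that $\bar c_{d-2}=0$. If $\bar c_{i+1}=0$, then $\bar c_i\partial=0$. But the dual of the Eagon--Northcott complex is exact and minimal at $L_i'$, since $Y$ is arithmetically Cohen--Macaulay. It thus has no nonzero constant cycle, and $\bar c_i=0$. By descending induction, $(L',\partial+zc)$ is a subcomplex.

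This subcomplex lifts the resolution of $I_Y$. Hence it defines a variety $\widetilde Y\supset X$ of minimal degree with hyperplane section $Y$. The bundle $\cE$ has at least two positive summands, since otherwise $x_1$ would divide $\Phi$. So $Y$ is not a hyperplane section of a cone over the Veronese surface. Thus $\widetilde Y$ is a scroll, the image of some $\bP(\cV)$, and we obtain \eqref{eq:ext} as in Case 1.

It remains to lift the equations. Let $\mathcal J\subset\Sym^\delta\cV$ be the sheaf of forms vanishing on the strict transform of $X$. Restriction to $z=0$ maps $\mathcal J$ to the bundle of relations of $\cR$, which is $\cO(d-2)$ or $\cO(b)\oplus\cO(b')$. This map is surjective, because its target is globally generated and all equations of $S$ lift to $X$. It is injective, because $\cR$ has no relations of degree less than $\delta$.

We obtain a lifting $\cA$ with $X\subset X_\cA$. By Lemma \ref{lem:flat}, their coordinate rings have the same Hilbert function, so $X=X_\cA$.
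\end{proof}

\subsection{Degeneration to split liftings}

We continue to write $\cV=\bigoplus_{i=1}^{r+1}\cO(e_i)$.

\begin{prop}\label{prop:split}
Let $\cR$ be a model of $S$, with $1\le r\le4$. Let $\cA$ be a lifting such that $X_\cA$ is a Fano threefold and
\begin{equation}\label{eq:ineq}
(\delta-1)e_1\ge b.
\end{equation}
Then there is a split lifting $\cA_0$ such that $X_{\cA_0}$ is a Fano threefold and $X_\cA\sim X_{\cA_0}$.
\end{prop}

\begin{proof}
By \eqref{eq:ineq}, there is a nonzero form $q$ of type $(\delta-1,b)$ that is a multiple of $x_1^{\delta-1}$. Its reduction $\bar q$ modulo $z$ is nonzero, since $e_1\ge1$.

Push out \eqref{eq:ext} along multiplication by $s\in\bA^1$ on $\cO$. This gives a family of extensions $\cV_s$, and maps $\varphi_s\colon\cV\to\cV_s$ that send $z$ to $sz$ and induce the identity on $\cE$. Let $\cA_s$ be the lifting on $\cV_s$ with forms
\[
\Psi_s=\varphi_s(\Psi),\qquad\Phi_s=\varphi_s(\Phi)+z\,\varphi_s(q).
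\]
For $s\ne0$, it is isomorphic to the lifting on $\cV$ with forms $\Psi$ and $\Phi+s^{-1}zq$. This tends to $\cA$ as $s\to\infty$. Hence, for general $s$, the threefold $X_{\cA_s}$ is Fano and connected to $X_\cA$.

At $s=0$ we have $\cV_0=\cE\oplus\cO$, and the forms are $\bar\Psi$ and $\bar\Phi+z\bar q$. The variable $z$ occurs in only one equation, and we can solve for it. So $X_{\cA_0}$ is birational to a fibration over $\bP^1$ with generic fibre $\bP(1,2,3)$, $\bP(1,1,2)$, $\bP^2$ or the quadric surface $\bar\Psi=0$, according as $r=1,2,3,4$. It is rational, by Tsen's theorem in the last case. By Lemma \ref{lem:rational} it is a Fano threefold, and the claim follows.
\end{proof}

\begin{prop}\label{prop:ineq}
In Proposition \ref{prop:lift}, suppose that $X$ is a degeneration of a smooth Fano threefold that is not a product. Then \eqref{eq:ineq} holds.
\end{prop}

\begin{proof}
Suppose that $e_{r+1}=0$ and that \eqref{eq:ineq} fails. Then no relation involves $x_{r+1}$. The anticanonical ring of $X$ is therefore $A'[x_{r+1}]$, where $A'$ is Gorenstein with $a$-invariant zero. The open subset $\Spec A'\subset X$ then has a non-rational singularity, a contradiction.

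Now suppose that $\cV$ is ample. Then $X=\Proj_{\bP^1}\cA$ is fibred over $\bP^1$. By Lemma \ref{lem:basic}, a nearby smooth threefold $X_t$ has a fibration in del Pezzo surfaces of degree $r$.

If $r=2$, then $X_t$ is hyperelliptic, and if $r=3$ it is trigonal. By Iskovskikh's classification (see \cite{IP99,CPS05}), and since $X_t$ is not a product, there are two possibilities. Either $r=2$ and $d\in\{3,4\}$ (families 2.2, 2.3), or $r=3$ and $d\in\{4,5,6\}$ (families 2.4, 2.5, 3.2). In all five cases, \eqref{eq:ineq} follows from $e_1\ge\lceil d/(r+1)\rceil$.

If $r=4$, then $X_t$ is again a relative intersection of two quadrics, with a bundle of linear forms of degree $d$ and a bundle of quadrics of degree $d-2$. The discriminant is a nonzero section of a line bundle on $\bP^1$ of degree
\[
16d-20(d-2)=40-4d.
\]
As $d\ge10$, all fibres are smooth. Hence $\rho(X_t)=7$, and $X_t$ is a product by \cite{MM81}. So this case does not occur.
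\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By Theorem \ref{thm:proper}, each $X_i$ has a degeneration $X_i'$ containing $(S,h)$. If $r(S)\ge5$, apply Proposition \ref{prop:linear}. If $r(S)=1$, both $X_i'$ are of type (c) in Theorem \ref{thm:JR}.

Otherwise, fix a model $\cR$ of $S$ as in Lemma \ref{lem:model}. By Propositions \ref{prop:lift}, \ref{prop:split} and \ref{prop:ineq}, each $X_i'$ is connected to a Fano threefold given by a split lifting of $\cR$. The split liftings are parametrized by an affine space, whose Fano locus is open and hence irreducible. Thus $X_1\sim X_2$.
\end{proof}

\section{Connected components of the moduli stack}

In this section we construct K3 surfaces that carry two families, and then prove Theorems \ref{thm:main} and \ref{thm:product}.

\subsection{Picard lattices}

We use the descriptions of the families in \cite{MM81}. Let $Q$ be the quadric threefold, $V_k$ the del Pezzo threefold of degree $k$, and $W$ the flag threefold. We start from the following lattices, in which unlisted products are zero.

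{\small
\[
\begin{array}{c|l|l|l}
Z&\text{basis}&\text{products}&-K_Z\\\hline
\bP^3&H&H^2=4&4H\\
Q&H&H^2=6&3H\\
V_k&H&H^2=2k&2H\\
\bP^1\times\bP^2&F,L&FL=3,\ L^2=2&2F+3L\\
W&L_1,L_2&L_i^2=2,\ L_1L_2=4&2L_1+2L_2\\
(\bP^1)^3&F_1,F_2,F_3&F_iF_j=2\ (i\ne j)&2\sum F_i\\
2.6&L_1,L_2&L_i^2=2,\ L_1L_2=4&L_1+L_2\\
2.8&H,E&H^2=4,\ E^2=-2&2H-E\\
2.18&F,L&FL=4,\ L^2=2&F+2L\\
3.1&F_1,F_2,F_3&F_iF_j=2\ (i\ne j)&\sum F_i\\
3.9&L,B_1,B_2&L^2=2,\ LB_i=1,\ B_i^2=-2&3L+\sum B_i\\
4.2&F_1,F_2,B_1,B_2&F_1F_2=2,\ F_iB_j=1,\ B_j^2=-2&2\sum F_i+\sum B_j
\end{array}
\]}

\noindent In the last two rows, $B_1$ and $B_2$ are the disjoint sections of the conic bundle over $\bP^2$ or $\bP^1\times\bP^1$.

Blowing up a curve $\Gamma$ of genus $\gamma$ adds a class $E$ with $A\cdot E=A\cdot\Gamma$ and $E^2=2\gamma-2$, and replaces $h$ by $h-E$. Blowing up a point adds an orthogonal class $E$ with $E^2=-2$, and replaces $h$ by $h-2E$. Products of old classes do not change.

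In the tables below, $X$ is the blowup of $Z$ in the listed centres. A curve is given by its degree or multidegree, with its genus as a subscript when the genus is positive. The letter $f$ denotes a nontrivial fibre of the first blowup, so that $E_1\cdot f=-1$. Otherwise the centres are disjoint. A vector $p\in\Lambda_X^\vee$ is given by its values on the basis for $Z$, followed by its values on the exceptional classes. Thus $p^2=pN^{-1}p^{t}$, where $N$ is the Gram matrix.

For example, in family 3.10 we have $H^2=6$, $HE_i=2$, $E_i^2=-2$ and $h=3H-E_1-E_2$. The class $H+E_1+E_2$ has square $10$ and is orthogonal to the $E_i$. For $p=(5;3,3)$ we get $p(h)=9$ and $p^2=\frac{11^2}{10}-\frac92-\frac92=\frac{31}{10}$.

\begin{lem}\label{lem:low}
Each family in Table \ref{tab:low} is carried by a K3 surface with $r(S)\le3$.
\end{lem}

\begin{proof}
In each row $p^2>0$ and $p(h)\in\{2,3\}$. Apply Lemma \ref{lem:glue} with $G=(0)$.
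\end{proof}

{\small
\begin{longtable}{c|c|c|c|c|c|c}
$D$&$X$&$Z$&centres&$p$&$p(h)$&$p^2$\\\hline\endhead
12&2.6&2.6&&$(1,1)$&2&$1/3$\\
&3.1&3.1&&$(1,1,1)$&3&$3/4$\\\hline
14&2.7&$Q$&$8_5$&$(2;3)$&3&$5/8$\\
&2.8&2.8&&$(1,0)$&2&$1/4$\\\hline
16&2.9&$\bP^3$&$7_5$&$(1;2)$&2&$4/17$\\
&2.10&$V_4$&$4_1$&$(2;1)$&3&$1/2$\\\hline
18&2.11&$V_3$&$1$&$(1;0)$&2&$2/13$\\
&3.3&$\bP^1\times\bP^2$&$(4,4)_3$&$(1,1;2)$&3&$3/7$\\
&3.4&2.18&$(2,0)$&$(1,1;0)$&3&$1/3$\\\hline
20&2.12&$\bP^3$&$6_3$&$(1;2)$&2&$1/5$\\
&2.14&$V_5$&$5_1$&$(2;1)$&3&$2/5$\\
&3.5&$\bP^1\times\bP^2$&$(5,2)$&$(1,1;2)$&3&$1/4$\\\hline
22&2.15&$\bP^3$&$6_4$&$(1;2)$&2&$1/6$\\
&2.16&$V_4$&$2$&$(1;0)$&2&$1/10$\\
&3.6&$\bP^3$&$1,\ 4_1$&$(1;0,1)$&3&$7/32$\\
\caption{Vectors giving elliptic pencils of low degree}\label{tab:low}
\end{longtable}}

Let $X'$ have Picard rank two and an extremal contraction of length one onto $\bP^2$, $\bP^3$ or $Q$. Then $h$ and the pullback $\xi$ of the hyperplane class form a basis of $\Lambda_{X'}$. In the three cases, the pair $(a,m)=(h\cdot\xi,\xi^2)$ is
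\[
(12-\deg\Delta,\ 2),\qquad(16-\deg\Gamma,\ 4),\qquad(18-\deg\Gamma,\ 6),
\]
where $\Delta$ is the discriminant curve and $\Gamma$ is the blown-up curve. This gives $(10,4)$ for family 2.12, $(8,2)$ for family 2.13, and the pairs in Table \ref{tab:high}.

\begin{lem}\label{lem:high}
For each row of Table \ref{tab:high}, some K3 surface carries both $X$ and $X'$.
\end{lem}

\begin{proof}
In each row $p(h)=a$ and $p^2>m$. Apply Lemma \ref{lem:glue} with $G=(m)$. Then $\langle h,\xi_1\rangle\simeq\Lambda_{X'}$.
\end{proof}

{\small
\begin{longtable}{c|c|c||c|c|c|c|c}
$D$&$X'$&$(a,m)$&$X$&$Z$&centres&$p$&$p^2$\\\hline\endhead
24&2.18&$(8,2)$&2.17&$\bP^3$&$5_1$&$(4;8)$&$64/25$\\
&&&3.7&$W$&$(3,3)_1$&$(3,3;4)$&$8/3$\\
&&&3.8&$\bP^1\times\bP^2$&$(4,2)$&$(2,3;5)$&$87/34$\\
&&&4.1&$(\bP^1)^3$&$(2,2,2)_1$&$(2,2,2;4)$&$8/3$\\\hline
26&2.20&$(9,2)$&2.19&$\bP^3$&$5_2$&$(4;7)$&$52/17$\\
&&&3.9&3.9&&$(3,0,0)$&$3$\\
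&&&3.10&$Q$&$2,\ 2$&$(5;3,3)$&$31/10$\\
&&&4.13&$(\bP^1)^3$&$(1,1,3)$&$(2,2,2;3)$&$32/11$\\\hline
28&2.21&$(14,6)$&3.11&$\bP^3$&$4_1,\ f$&$(6;8,2)$&$47/7$\\
&&&3.12&$\bP^3$&$1,\ 3$&$(6;3,7)$&$7$\\
&&&4.2&4.2&&$(3,3,1,1)$&$7$\\
&&&5.1&$Q$&$2,\ f,f,f$&$(8;5,1,2,2)$&$43/7$\\\hline
30&2.24&$(9,2)$&2.22&$\bP^3$&$4$&$(4;7)$&$5/2$\\
&&&2.23&$Q$&$4_1$&$(4;3)$&$21/8$\\
&&&3.13&$W$&$(2,2)$&$(3,3;3)$&$27/10$\\
&&&4.3&$(\bP^1)^3$&$(1,1,2)$&$(2,2,2;3)$&$8/3$\\\hline
32&2.25&$(12,4)$&3.14&$\bP^3$&point, $3_1$&$(5;2,4)$&$38/9$\\
&&&3.15&$Q$&$1,\ 2$&$(6;2,4)$&$72/17$\\
&&&4.4&$Q$&$2,\ f,f$&$(6;4,1,1)$&$22/5$\\
&&&4.5&$\bP^1\times\bP^2$&$(2,1),\ (1,0)$&$(2,4;3,1)$&$56/13$\\\hline
34&2.26&$(15,6)$&3.16&$\bP^3$&$3,\ f$&$(6;7,2)$&$32/5$\\
&&&4.6&$\bP^3$&$1,\ 1,\ 1$&$(6;3,3,3)$&$72/11$\\\hline
38&2.27&$(13,4)$&3.19&$Q$&two points&$(7;2,2)$&$25/6$\\
&&&3.20&$Q$&$1,\ 1$&$(5;1,1)$&$29/7$\\
&&&3.21&$\bP^1\times\bP^2$&$(2,1)$&$(2,4;3)$&$95/22$\\\hline
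40&2.29&$(16,6)$&2.28&$\bP^3$&$3_1$&$(5;4)$&$56/9$\\
&&&3.22&$\bP^1\times\bP^2$&$(0,2)$&$(4,4;4)$&$56/9$\\\hline
46&2.31&$(17,6)$&2.30&$\bP^3$&$2$&$(5;3)$&$37/6$\\
\caption{Vectors joining a family to one of Picard rank two}\label{tab:high}
\end{longtable}}

\begin{lem}\label{lem:rest}
Each of the pairs of families $(3.17,3.18)$, $(3.17,4.7)$, $(3.20,4.8)$ and $(3.23,3.24)$ is carried by a common K3 surface.
\end{lem}

\begin{proof}
\textbf{Degree 36.} A member of family 3.17 is a divisor of degree $(1,1,1)$ in $\bP^1\times\bP^1\times\bP^2$, with hyperplane classes $F_1,F_2,L$. Its lattice has the basis $h,L,L+F_1$. The last two classes have degrees $10,18$ and Gram matrix $G=\left(\begin{smallmatrix}2&5\\5&8\end{smallmatrix}\right)$.

Family 3.18 is obtained from $\bP^3$ with centres $1,2$; take $p_1=(4;2,4)$ and $p_2=(6;2,4)$. Family 4.7 is obtained from $W$ with centres $(1,0),(0,1)$; take $p_1=(3,3;1,1)$ and $p_2=(5,6;2,2)$. In both cases the degrees are $10,18$, and $(p_i\cdot p_j)-G$ equals, respectively,
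\[
\frac1{13}\begin{pmatrix}6&3\\3&8\end{pmatrix},\qquad\begin{pmatrix}10/13&0\\0&2/3\end{pmatrix}.
\]
These are positive definite, so Lemma \ref{lem:glue} applies.

\smallskip
\textbf{Degree 38.} The lattice of family 3.20 has the basis $h,H-E_1,H-E_2$. The last two classes have degree $11$, square $2$ and product $4$.

Family 4.8 is obtained from $(\bP^1)^3$ with centre $(0,1,1)$. The vector $p=(2,2,2;1)$ has $p(h)=11$ and $p^2=3$. Apply Lemma \ref{lem:glue} with $G=(2)$, and put $\xi'=F_1+F_2+F_3-\xi_1$. Then $h\cdot\xi'=11$, $\xi'^2=2$ and $\xi_1\cdot\xi'=4$. The sublattice $\langle h,\xi_1,\xi'\rangle=\langle E,\xi_1,F_1+F_2+F_3\rangle$ is primitive.

\smallskip
\textbf{Degree 42.} A member of family 3.23 is the blowup of $\bP^3$ in a point, with exceptional class $E$, and then in a conic through that point. Its lattice has the basis $h,H-E,H$. The last two classes have degrees $11,14$ and Gram matrix $G=\left(\begin{smallmatrix}2&4\\4&4\end{smallmatrix}\right)$.

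Family 3.24 is obtained from $W$ with centre $(0,1)$. The vectors $p_1=(3,3;1)$ and $p_2=(4,4;2)$ have degrees $11,14$, and
\[
(p_i\cdot p_j)-G=\frac1{22}\begin{pmatrix}19&-8\\-8&8\end{pmatrix}
\]
is positive definite. Again Lemma \ref{lem:glue} applies.
\end{proof}

\subsection{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The degree is locally constant on $\cM$, so necessity follows from Lemma \ref{lem:basic}. The families of index at least two under consideration are 1.11--1.16 and 2.32, and no two of them have the same degree. It remains to treat index one. In degree $2$ there is only one family.

\smallskip
\textbf{Degree 4.} The families are 1.2 and 2.1. A member $X$ of family 2.1 is the blowup of a sextic $w^2=y^3+\Psi y+\Phi$ in $\bP(1,1,1,2,3)$ along the curve over a point of $\bP^2$. Pull back $\Psi$ and $\Phi$ to $\mathbb F_1=\bP(\cO(2)\oplus\cO(1))$. This presents $X$ by a $1$-model with $d=3$. For general $z$, it is a lifting of a model of the K3 surface $S=\{z=0\}$, and $r(S)=1$.

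Here \eqref{eq:ineq} reads $10\ge6$. By Proposition \ref{prop:split}, $X$ is connected to a Fano threefold containing $(S,h)$ whose anticanonical image is the cone over a twisted cubic. This threefold is of type (c) in Theorem \ref{thm:JR}.

By Theorem \ref{thm:proper}, a degeneration of quartic threefolds also contains $(S,h)$. It has no fibration over $\bP^1$ by Lemma \ref{lem:basic}, so it too is of type (c). The two families are therefore connected.

\smallskip
\textbf{Degrees $6,8,\dots,18$ and $22$.} In each of these degrees there is a family of Picard rank one, and every K3 surface with primitive $h$ of that degree carries it.

For families 2.2 and 2.3, a general anticanonical section has $r(S)=2$. For families 2.4, 2.5 and 3.2, it has $r(S)=3$. Lemma \ref{lem:low} covers all the other families of higher Picard rank. By Theorem \ref{thm:criterion}, each is connected to the family of Picard rank one.

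\smallskip
\textbf{Degree 20.} The families are 2.12, 2.13, 2.14 and 3.5. Consider the surfaces of Lemma \ref{lem:low} for 2.12, 2.14 and 3.5. They contain, respectively, the classes
\[
H-\xi_1,\qquad H-E+\xi_1,\qquad F+2\xi_1,
\]
whose degrees and squares are $(8,2)$, $(8,2)$ and $(10,4)$. Each class spans a primitive sublattice together with $h$. So these surfaces also carry 2.13, 2.13 and 2.12, respectively, and Theorem \ref{thm:criterion} connects all four families.

\smallskip
\textbf{Degrees at least 24.} Every remaining family occurs in Table \ref{tab:high} or in Lemma \ref{lem:rest}. In each degree, the listed pairs form a connected graph. Theorem \ref{thm:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
The threefolds $\bP^1\times V$ form an irreducible family. Their locus is open in $\cM$, because both projections deform by Lemma \ref{lem:basic}. We show that it is closed.

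Let $X_t$ be a family of Fano threefolds over a pointed curve, with $X_t=\bP^1\times V_t$ for $t\ne0$. We allow shrinking and finite base change. Choose a family of K3 surfaces $S_t\in|-K_{X_t}|$, including $t=0$.

For $t\ne0$, the surface $S_t$ has an equation $uq_1=vq_0$. Here $u,v$ is a basis of $H^0(-K_{V_t})$, and $q_0,q_1$ are binary quadrics, which are coprime because $S_t$ is irreducible. Thus $S_t$ is the pullback of the anticanonical pencil of $V_t$ under a double cover $\bP^1\to\bP^1$. The covering involution preserves the polarization. It extends to $S_0$, since the moduli stack of polarized K3 surfaces is separated.

Every $S_t$, including $S_0$, has degree $6$ and a polarization with base points. So $h=4F+\Sigma$ for an elliptic pencil $F$ with section $\Sigma$, and the $S_t$ form a family of minimal Weierstrass models
\[
w^2=y^3+\alpha_t(s_0,s_1)\,y+\beta_t(s_0,s_1),\qquad\deg\alpha_t=8,\quad\deg\beta_t=12.
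\]
The involution acts nontrivially on the base for $t\ne0$, hence also for $t=0$. Choose coordinates in which it is $s_1\mapsto-s_1$. Its action on the fundamental line bundle $\cO(2)$ is the standard one up to sign, so $\alpha_t$ and $\beta_t$ are invariant. Write $\alpha_t=\alpha_t'(s_0^2,s_1^2)$ and $\beta_t=\beta_t'(s_0^2,s_1^2)$.

The Weierstrass data $(\alpha_t',\beta_t')$ are minimal, because their pullbacks are. They define a family of Du Val del Pezzo surfaces $V_t'\subset\bP(1,1,2,3)$, and $S_t=\{us_1^2=vs_0^2\}$ in $\bP^1\times V_t'$. For $t\ne0$, this pair is $(X_t,S_t)$. By Theorem \ref{thm:proper}(2), $X_0\simeq\bP^1\times V_0'$.
\end{proof}

\begin{rem}
A common K3 surface need not exist for toric families. Families 2.33 and 2.34 both have degree $54$ and index one. Their lattices contain classes $\xi,\xi'$ with degree and square $(15,4)$ and $(21,8)$. On a surface carrying both, the projections of $\xi,\xi'$ to $h^\perp$ would have square $-1/6$, and their product would be congruent to $1/6$ modulo $\bZ$. They would then be opposite, so that $3(\xi+\xi')=2h$. This contradicts the primitivity of $h$.
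\end{rem}

\end{document}
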